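# A quasi-polynomial bound in the genus for graph isomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been known since 1980 that isomorphism of $n$-vertex graphs of Euler genus $g$ can be tested in polynomial time when $g$ is fixed. The best explicit bounds known to us are $2^{O(g^4\log g)}n^{O(1)}$ and $n^{(\log g)^{O(1)}}$, both due to Neuen. We give an algorithm that runs in time $2^{(\log g)^{O(1)}}n^{O(1)}$, which improves on both.

The algorithm rests on a structural result: once three vertices of a 3-connected graph are fixed, one can compute in polynomial time an isomorphism-invariant colouring whose classes have size polynomial in $g$. To prove it, we cut the graph into nested regions by means of harmonic functions. We then apply a growth argument loosely modelled on one that Houdaigoui and Kawarabayashi used for nested cycles in excluded minors. As a subsidiary result, we obtain a Hurwitz-type bound on the orbits of automorphism groups.

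## 1 Introduction

Whether graph isomorphism can be tested in polynomial time is one of the oldest questions in algorithmic graph theory. The best general algorithm, due to Babai [3], takes quasi-polynomial time. Much of the work on the problem concerns restricted classes, and graphs on surfaces were among the first to be studied.

In 1972, Hopcroft and Tarjan [11] gave an efficient algorithm for planar graphs. In 1980, Filotti and Mayer [5] and Miller [18] obtained time $n^{O(g)}$ for graphs of genus $g$. This bound also follows from the work of Grohe and Kiefer [7] on the Weisfeiler–Leman dimension. In 2015, Kawarabayashi [14] presented an algorithm running in time $f(g)\cdot n$, with no explicit bound on $f$.

Babai's methods then led to running times $n^{(\log k)^{O(1)}}$, where $k$ is the maximum degree [8] or the order of an excluded minor [9]. For the genus, the two best explicit bounds known to us are the following.

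**Theorem 1.1 (Neuen [20]).** *Isomorphism of graphs of Euler genus at most $g$ can be tested in time $n^{(\log g)^{O(1)}}$.*

**Theorem 1.2 (Neuen [21]).** *Isomorphism of graphs of Euler genus at most $g$ can be tested in time $2^{O(g^4\log g)}n^{O(1)}$.*

Both theorems extend to graphs that exclude $K_{3,h}$ as a minor. They are incomparable: the first has $g$ in the exponent of $n$, while the second is super-exponential in $g$. They leave open whether the quasi-polynomial cost of Babai's algorithm can be confined to the genus. Our main result shows that it can. Throughout, $g\ge2$, and $c$ is the exponent in Babai's theorem (Theorem 4.6). By Helfgott's analysis [10], one may take $c=3$.

**Theorem 1.3.** *Isomorphism of $n$-vertex graphs of Euler genus at most $g$ can be tested deterministically in time $2^{O((\log g)^c)}\,n^{O(1)}$. The algorithm needs neither $g$ nor an embedding.*

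We deduce it from a structural statement.

**Theorem 1.4.** *Given a 3-connected graph $G$ and a set $R$ of three vertices, one can compute in time $n^{O(1)}$ an invariant colouring of $(G,R)$ with the following property. If $G$ has Euler genus at most $g$, then every colour class has $O(g^{43})$ vertices.*

One counting step in the proof of Theorem 1.4 is loosely modelled on an argument of Houdaigoui and Kawarabayashi [12], who used it to bound the excluded minors for a surface (see also [13]). They move outwards through nested cycles and count enclosed faces that become noncontractible in a second embedding. Minimality forces this count to grow geometrically, and the genus caps it. Hence there are only $O(\log g)$ layers.

We use an analogous count, with symmetry in the place of minimality. Our layers are nested regions, and we count the innermost nonplanar regions that they contain. Whenever a layer holds $m$ regions that we cannot tell apart, the count is multiplied by at least $m$. The genus again caps the count, so ambiguity cannot accumulate from layer to layer. Our count shares only this outline with [12], and not its re-embedding step or its theorems.

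The layers themselves need a different construction, since they must be preserved by isomorphisms and an embedding need not be. We build them from Tutte's barycentric drawing [25]. The use of positive, negative and zero sets to find a $K_{3,3}$ minor is classical in proofs of Tutte's theorem. Kiefer, Ponomarenko and Schweitzer [15] related his drawing to colour refinement on planar graphs. Linial, Lovász and Wigderson [16] related the dimension of such drawings to connectivity. Building minors from colour classes is a technique of [9, 20, 21].

Theorem 1.4 has the following immediate consequence.

**Corollary 1.5.** *Let $G$ be a 3-connected graph of Euler genus at most $g$. If a group of automorphisms of $G$ preserves a set of three vertices, then each of its vertex orbits has size $O(g^{43})$.*

The automorphisms here need not extend to any surface. The closest results that we know are the Hurwitz-type theorems of Babai [2] and Thomassen [24] for vertex-transitive graphs. The appendix gives a linear lower bound.

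We note two algorithmic consequences. First, isomorphism can be tested in polynomial time up to genus $2^{O((\log n)^{1/c})}$, whereas Theorem 1.2 reaches only $O((\log n/\log\log n)^{1/4})$. Second, our algorithm is a polynomial-time Turing reduction to string isomorphism on $g^{O(1)}$ positions. Every graph has Euler genus at most $n^2$, so a polynomial dependence on $g$ would place graph isomorphism in P.

## 2 Overview of the proof and the paper

Let $G$ be 3-connected, and let $R$ be a set of three vertices. A *region* is a connected set of vertices that avoids $R$ and has a connected complement. The proof has three steps.

- **We first cut every region into smaller regions (Subsections 5.1 and 5.2).** We draw the region barycentrically inside a simplex and remove the vertices at which the drawing is not one-dimensional, which we call *pins*. Each remaining component is a region with $O(g^2)$ neighbours. Each pin is determined, up to $O(g^2)$ choices, by three neighbours of the original region.

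- **We then bound the ambiguity along a chain of nested regions (Subsections 5.3, 6.1 and 6.2).** A chain may be very long, and one layer may contribute a factor $g^{O(1)}$. A growth argument shows that only $O(\log g)$ layers contribute a factor larger than one, and that the product of all factors is $g^{O(1)}$.

- **We finally test isomorphism two colour classes at a time (Subsection 6.3).** Each test calls Babai's algorithm on $g^{O(1)}$ positions.

Section 3 fixes the notation, and Section 4 collects known and elementary facts. Section 5 proves the structural tools, which Section 6 assembles. Section 7 lists open problems.

## 3 Definitions and notations

#### Basics

Graphs are finite and simple. For a vertex set $X$, we write $N(X)$ for the set of vertices outside $X$ that have a neighbour in $X$, and $N[X]=X\cup N(X)$. The set $X$ is *connected* if it induces a nonempty connected subgraph. Two disjoint sets are *adjacent* if an edge joins them. We write $\mathrm{eg}(G)$ for the Euler genus of $G$ and refer to [19] for graphs on surfaces.

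#### Colourings

A *coloured graph* has colours on its vertices and on its ordered pairs of adjacent vertices. Isomorphisms must preserve these colours. A construction is *invariant* if every isomorphism between two inputs carries the first output to the second. In particular, an invariant colouring gives a vertex and its image the same colour.

#### Equitable partitions

A partition of the vertices is *equitable* if, for all classes $X$ and $Y$, the vertices of $X$ all have the same number of neighbours in $Y$. Its *quotient* is the graph whose nodes are the classes, two of them being joined when they are adjacent. In that case, every vertex of either class has a neighbour in the other.

Colour refinement computes in polynomial time the coarsest equitable refinement of an ordered partition, together with an invariant numbering of its classes [4].

## 4 Preliminary results

### 4.1 Basic results on graphs on surfaces

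**Lemma 4.1.** *Let $\mathrm{eg}(G)\le g$ and $t=2g+3$. There are no $t+3$ pairwise disjoint connected sets in $G$ such that each of the first three is adjacent to each of the others.*

*Proof.* Such sets give a $K_{3,t}$ minor. Euler's formula for bipartite graphs then gives $3t\le2(t+3)-4+2g$, that is, $t\le2g+2$. ∎

**Proposition 4.2 ([19, Section 4.4], Richter [22]).** *Euler genus is additive over components and over blocks. If two edge-disjoint connected graphs $H_1,H_2$ share exactly two vertices $x,y$, then*
$$\mathrm{eg}(H_1\cup H_2)=\min\{\mathrm{eg}(H_1+xy)+\mathrm{eg}(H_2+xy),\ \mathrm{eg}(H_1)+\mathrm{eg}(H_2)+2\}.$$

In particular, if $k$ edge-disjoint connected nonplanar graphs pairwise meet in the same set of at most two vertices, then their union has Euler genus at least $k$.

The next statement combines the block tree with Tutte's decomposition of each block. An *adhesion set* of a tree decomposition is the intersection of two adjacent bags. The *torso* of a bag is the subgraph that it induces, with each of its adhesion sets made complete.

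**Proposition 4.3 (Tutte [26]).** *Every connected graph $H$ has an invariant tree decomposition whose adhesion sets have size at most two. Each torso is a minor of $H$, and it is 3-connected, or a cycle, or has at most two vertices.*

**Proposition 4.4 (Mani [17]).** *Every 3-connected planar graph is the graph of a convex polytope in $\mathbb R^3$ whose isometries induce all the automorphisms of the graph.*

Three vertices of a convex polytope are never collinear. Hence at most two automorphisms of such a graph fix three given vertices.

### 4.2 Basic results on isomorphism

**Proposition 4.5 (Hopcroft and Tarjan [11]; see also [15, 21]).**

1. *Canonical forms of vertex-coloured planar graphs can be computed in polynomial time.*
2. *Isomorphism of two graphs can be decided in polynomial time, given an oracle for isomorphism of coloured 3-connected minors of these graphs.*

**Theorem 4.6 (Babai [3]).** *There is a constant $c$ with the following property. Given two strings indexed by an $m$-element set, and generators of a permutation group on that set, one can compute in time $2^{O((\log m)^c)}$ the set of group elements that take the first string to the second. This set is empty, or it is a coset, given by a representative and generators.*

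The following lemma is the tower-of-groups method [1, 6], with Theorem 4.6 used at each step.

**Lemma 4.7.** *Isomorphism of coloured graphs whose vertex colour classes have size at most $k$, where $k\ge2$, can be tested in time $2^{O((\log k)^c)}n^{O(1)}$.*

*Proof.* Let $G,G'$ be the graphs. Start with all bijections $V(G)\to V(G')$ that preserve the vertex colours. For each union $W$ of at most two classes of $G$ in turn, we keep only the bijections that preserve adjacency and colours on $W\times W$. The bijections left at the end are the isomorphisms.

Suppose the current set is a nonempty coset $\sigma\Gamma$, where $\Gamma$ preserves every class of $G$. Record $G[W]$ as a string on $W\times W$, and do the same for the pullback of $G'[\sigma(W)]$ by $\sigma$. Apply Theorem 4.6 to the group induced by $\Gamma$ on these at most $4k^2$ positions. The preimage in $\Gamma$ of the answer is computed by standard polynomial-time methods [23], and it gives the next set. There are at most $n^2$ steps. ∎

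### 4.3 Regions and harmonic functions

From here to the end of Subsection 6.2, $G$ is a 3-connected graph with $\mathrm{eg}(G)\le g$, and $R$ is the vertex set of a triangle of $G$. We set
$$t=2g+3,\qquad r=2t,\qquad s=r^2+r+2,\qquad \beta=s^3rt .$$

**Definition (Region).** A *region* is a connected set $Z\subseteq V(G)\setminus R$ such that $G-Z$ is connected. Its *terminals* are the vertices of $N(Z)$. Its *bridge* $B(Z)$ is the graph on $N[Z]$ formed by the edges that have an end in $Z$. We call $Z$ *planar* if $B(Z)$ is planar.

Since $G$ is 3-connected and $Z$ avoids $R$, every region has at least three terminals.

Let $Z$ be a region and $A=N(Z)$. A function $f:N[Z]\to\mathbb R$ is *harmonic* if its value at each vertex of $Z$ is the average of its values at the neighbours. For $a\in A$, let $h_a(v)$ be the probability that the simple random walk from $v$ first meets $A$ at $a$. Each $h_a$ is harmonic, and it is positive on $Z$ because $Z$ is connected.

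Put $h(v)=(h_a(v))_{a\in A}$. These points lie in the hyperplane $\mathcal H\subset\mathbb R^A$ where the coordinates sum to 1, and the terminals are sent to the unit vectors. Three points of $\mathcal H$ are collinear if and only if they are linearly dependent.

**Lemma 4.8.** *Let $f$ be harmonic.*

1. *If $X\subseteq Z$ and $f$ vanishes on $N(X)$, then $f$ vanishes on $X$.*
2. *Every vertex with $f>0$ is joined to a terminal by a path on which $f>0$. The same holds for $f<0$.*
3. *If $z\in Z$ has $f(z)=0$ and a neighbour with $f\ne0$, then it has neighbours of both signs.*
4. *If an equitable partition of $B(Z)$ has $\{a\}$ as a class and $A$ as a union of classes, then $h_a$ is constant on each class.*

*Proof.* Let $\emptyset\ne X\subseteq Z$. If the maximum of $f$ on $N[X]$ is attained at a vertex of $X$, then it is attained at all neighbours of that vertex. It is therefore attained on $N(X)$, and so is the minimum. This gives (1). Applied to a component of $\{f>0\}$ or $\{f<0\}$ without terminals, it gives (2). Item (3) follows from averaging. For (4), the classes visited by the random walk form a Markov chain. ∎

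By (1), $h_a$ is the unique solution of a linear system with small integer coefficients. So $h$ can be computed exactly in polynomial time.

## 5 Structural tools for the main proof

In Subsections 5.1 and 5.2, we fix a region $Z$, with terminal set $A$ and map $h$.

### 5.1 Tame functions

**Definition (Tame).** A harmonic function $f$ is *tame* if there are at most three pairwise disjoint connected sets of $G$, called *domains*, such that:

- every vertex with $f\neq0$ lies in a domain;
- no domain contains vertices of both signs;
- no domain contains a vertex of $Z$ with $f=0$.

Domains may contain vertices outside $N[Z]$. By Lemma 4.8(2), every linear combination of three functions $h_a,h_b,h_d$ is tame: take the components of $\{f>0\}$ and of $\{f<0\}$.

**Lemma 5.1.** *Let $f$ be tame, and let $D\subseteq Z$ be a connected set on which $f$ vanishes. At most $r$ vertices $y\in N(D)\cap Z$ have $f(y)=0$ and a neighbour with $f\ne0$.*

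*Proof.* By Lemma 4.8(3), each such $y$ is adjacent to a positive domain and to a negative domain. There are at most two such pairs of domains. The domains avoid $D$ and all these vertices $y$. Apply Lemma 4.1 to $D$ and the two domains of a pair: each pair serves fewer than $t$ vertices. ∎

The next lemma is the reason why our bounds on the number of terminals do not depend on $|A|$.

**Lemma 5.2.** *Let $z\in Z$, and let $\Lambda$ be either the point $h(z)$ or a line of $\mathcal H$ through it. There is a tame function $f$ such that $f(v)=0$ if and only if $h(v)\in\Lambda$.*

*Proof.* Since $\dim\mathcal H\ge2$, some line through $h(z)$ contains no other point of the image of $h$. So we may assume that $\Lambda$ is a line, through $p=h(z)$ and another point $p'$.

The vectors $w_a=(p_a,p'_a)$, for $a\in A$, are nonzero and span $\mathbb R^2$. Call two terminals *parallel* if their vectors are. For $q\in\mathbb R^A$, put $w_a^q=(p_a,p'_a,q_a)$. If $q\in\mathcal H\setminus\Lambda$, these vectors span $\mathbb R^3$.

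Given a partition $A=A_1\cup A_2\cup A_3$ and positive weights $\omega_a$, define
$$F(q)=\det\Big(\sum_{a\in A_1}\omega_aw_a^q,\ \sum_{a\in A_2}\omega_aw_a^q,\ \sum_{a\in A_3}\omega_aw_a^q\Big).$$
This is a linear function of $q$ that vanishes on $\Lambda$, so $f=F\circ h$ is harmonic. Expanding along the last row gives $f(a)=\alpha_i\omega_a$ for $a\in A_i$, where $\alpha_1,\alpha_2,\alpha_3$ are the cofactors.

We will choose the partition so that the following holds.

> $(*)$ For each $q\in\mathcal H\setminus\Lambda$, there are $a_i\in A_i$ such that $w_{a_1}^q,w_{a_2}^q,w_{a_3}^q$ are independent.

Then $F(q)$ is a nonzero polynomial in the weights for each such $q$. For generic weights, $f$ therefore has the required zero set.

For tameness, it suffices to find disjoint connected sets $T_i\supseteq A_i$ in $G-Z$, one for each $i$ with $\alpha_i\ne0$. Indeed, take as domains the components of $\{f>0\}\cup\bigcup_{\alpha_i>0}T_i$ and those of $\{f<0\}\cup\bigcup_{\alpha_i<0}T_i$. By Lemma 4.8(2), each of them contains some $T_i$.

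Let $T$ be a minimal tree in $G-Z$ that contains $A$. Its leaves are terminals. There are three cases.

- *Two leaves $a,b$ are not parallel.* Take $T_1=\{a\}$, $T_2=\{b\}$, $T_3=T-a-b$, and $A_i=A\cap T_i$. The independent vectors $w_a^q,w_b^q$ extend to a basis, which gives $(*)$.

- *All leaves are parallel, and exactly one terminal $b$ is not parallel to them.* Let $a$ be a leaf, and take $A_1=\{a\}$, $A_2=\{b\}$, $A_3=A\setminus\{a,b\}$. Then $(*)$ holds as before. All terminals of $A_1\cup A_3$ are parallel, so $\alpha_2=0$. Take $T_1=\{a\}$ and $T_3=T-a$.

- *All leaves are parallel, and two terminals $b,b'$ are not parallel to them.* Delete an edge of $T$ between $b$ and $b'$. Each side contains a leaf of $T$. Let $T_3$ be the side of $b'$, and let $a$ be a leaf of $T$ on the side of $b$. Put $T_1=\{a\}$, let $T_2$ be the rest of that side, and put $A_i=A\cap T_i$.

  Let $P$ be the plane spanned by $w_a^q$ and $w_b^q$. If $w_d^q\notin P$ for some $d\in A_3$, then $a,b,d$ satisfy $(*)$. Otherwise $w_a^q$ and $w_{b'}^q$ span $P$, and $w_d^q\notin P$ for some $d\in A_2$. Then $a,d,b'$ satisfy $(*)$. ∎

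### 5.2 Pins

**Definition (Pin).** A vertex of $Z$ is *still* if all its neighbours have the same image under $h$ as it has. Otherwise it is *moving*. Two moving vertices $y,z$, possibly equal, are *linked* if $h(y)=h(z)$ and they are joined by a path whose inner vertices are still. A moving vertex $z$ is a *pin* if, for some $y$ linked to $z$, the set $h(N[y]\cup N[z])$ is not contained in a line.

In this situation $y$ is a pin as well.

**Lemma 5.3.** *A moving vertex $y$ is linked to at most $r$ other vertices.*

*Proof.* Let $D$ consist of $y$ and the still vertices that can be reached from $y$ through still vertices. Then $h$ is constant on $D$, and every other vertex linked to $y$ lies in $N(D)$. Apply Lemma 5.1 to the function that Lemma 5.2 gives for the point $h(y)$. ∎

**Proposition 5.4.** *The region $Z$ contains a pin. After the pins are deleted from $G[Z]$, every component $C$ is a region with at most $s$ terminals.*

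*Proof.* We first show that $h(N[C])$ lies in a line. If all vertices of $C$ are still, then $h$ is constant on $N[C]$.

Otherwise, for each moving $z\in C$, the set $h(N[z])$ spans a line $L_z$, since $z$ is not a pin. Let two moving vertices $y,z\in C$ be joined by a path in $C$ whose inner vertices are still. If $h(y)\ne h(z)$, this path is an edge, so $L_y=L_z$. If $h(y)=h(z)$, the two vertices are linked, and $L_y=L_z$ because they are not pins. As $C$ is connected, all these lines are one line $L$. A still vertex of $C$ and its neighbours have the same image as a nearest moving vertex of $C$. Hence $h(N[C])\subseteq L$.

No three unit vectors are collinear. So $C\ne Z$, which shows that a pin exists, and $|N(C)\cap A|\le2$.

We now bound $|N(C)|$ and show that each vertex of $N(C)$ is joined to $A$ in $G-C$. The latter implies that $G-C$ is connected, because $G-Z$ is connected and every component of $G-C$ meets $N(C)$.

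*Suppose that all vertices of $C$ are still.* Let $f$ be given by Lemma 5.2 for the point $h(C)$. Each vertex of $N(C)\cap Z$ is a pin, so it has $f=0$ and a neighbour with $f\ne0$. By Lemma 5.1, there are at most $r$ such vertices. Lemma 4.8(2) gives the paths to $A$, and they avoid $C$.

*Suppose that $C$ has a moving vertex.* Let $f$ be given by Lemma 5.2 for $L$. Let $C^+$ be the component containing $C$ of the subgraph induced by
$$\{z\in Z: h(N[z])\subseteq L\},$$
and let $Y=N(C^+)\cap Z$. Every vertex of $Y$ has $f=0$ and a neighbour with $f\ne0$. As above, $|Y|\le r$, and each vertex of $Y$ is joined to $A$ in $G-C$.

Let $z\in N(C)\setminus(A\cup Y)$. Then $z$ is a pin that lies in $C^+$. So it is linked, by a path $Q$, to a vertex $y$ with $h(N[y])\not\subseteq L$. The inner vertices of $Q$ lie in $C^+$, and therefore $y\in Y$. By Lemma 5.3, there are at most $r^2$ such vertices $z$. Thus $|N(C)|\le 2+r+r^2=s$.

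It remains to check that $Q$ avoids $C$. Its ends are pins. If an inner vertex of $Q$ were in $C$, it would be joined through still vertices to a moving vertex $x\in C$. Then $x$ would be linked to $y$. Since $h(N[x])$ spans $L$, the vertex $x$ would be a pin, a contradiction. ∎

For an ordered triple $\tau=(a,b,d)$ of distinct terminals, let $\mathcal P_\tau$ be the coarsest equitable partition of $B(Z)$ that refines
$$\big(\{a\},\ \{b\},\ \{d\},\ A\setminus\{a,b,d\},\ Z\big).$$

**Proposition 5.5.** *For every pin $z$, there is a triple $\tau$ such that the class of $z$ in $\mathcal P_\tau$ has at most $rt$ vertices.*

*Proof.* Let $y$ witness that $z$ is a pin. Choose a neighbour $u$ of $z$ with $h(u)\ne h(z)$, and then $u'\in N[y]\cup N[z]$ such that $h(z),h(u),h(u')$ are not collinear. These three vectors are linearly independent. They remain so when restricted to some three coordinates $\tau=(a,b,d)$. By Lemma 4.8(4), the map $h_\tau=(h_a,h_b,h_d)$ is constant on the classes of $\mathcal P_\tau$.

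The path linking $z$ to $y$ projects to a walk in the quotient. Extract from it a path $X_0,\dots,X_m$ with $z\in X_0$ and $y\in X_m$, where possibly $m=0$. Let $U=X_0\cup\dots\cup X_m$. Then $U\subseteq Z$, and $h_\tau$ is constant on $U$.

**Claim.** *There are no $t$ disjoint connected subsets of $U$ that each meet all of $X_0,\dots,X_m$.*

*Proof of the claim.* In the quotient, contract $X_0,\dots,X_m$ to a single node $x$. Suppose that at most two classes other than $x$ meet all paths from $x$ to $\{a\}$, $\{b\}$ and $\{d\}$. Some combination $f$ of $h_a,h_b,h_d$, with coefficients not all zero, vanishes on these separating classes. It also vanishes on $A\setminus\{a,b,d\}$.

Let $K$ be the set of vertices that can be reached from $U$ inside $Z$ without meeting the separating classes. Then $f$ vanishes on $N(K)$, and hence on $N[K]$ by Lemma 4.8(1). But $z,u,u'\in N[K]$, which contradicts the choice of $\tau$.

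By Menger's theorem, there are therefore paths from $\{a\}$, $\{b\}$ and $\{d\}$ to $x$ that share only $x$. Let $S_1,S_2,S_3$ be the unions of the classes on these paths, with $x$ omitted. Each $S_j$ is connected, since its first class is a single vertex and each later vertex has a neighbour in the preceding class. Moreover, for each $j$, all vertices of some $X_i$ have a neighbour in $S_j$. The claim follows from Lemma 4.1. ∎

If $m=0$, the claim gives $|X_0|<t$. Suppose that $m\ge1$. By equitability, each component of $G[X_1\cup\dots\cup X_m]$ meets all of $X_1,\dots,X_m$, and each vertex of $X_0$ is adjacent to such a component. Assign each vertex of $X_0$ to one adjacent component.

Let $f$ be a combination of $h_a,h_b,h_d$ with $f(z)=0$ and $f(u)\ne0$. It is tame and vanishes on $U$, and every vertex of $X_0$ has a neighbour in the class of $u$. By Lemma 5.1, each component receives at most $r$ vertices. Hence at least $|X_0|/r$ components receive a vertex. Add to each of them one vertex that it received. The resulting sets are as in the claim, so $|X_0|/r<t$. ∎

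### 5.3 Planar and nonplanar regions

**Proposition 5.6.** *Let $Z$ be a planar region with terminal set $A$. The automorphisms of $B(Z)$ that preserve $A$ have orbits of size at most $16|A|^3$ on $Z$.*

*Proof.* Let $z\in Z$. By 3-connectivity, $B(Z)$ contains three paths from $z$ to distinct terminals $a_1,a_2,a_3$ that share only $z$. The subgroup $\Gamma$ fixing these terminals has index at most $|A|^3$. It suffices to show that the $\Gamma$-orbit of $z$ has size at most 16.

Take the decomposition of $B(Z)$ from Proposition 4.3. Subdivide each tree edge by a node whose bag is the adhesion set, so that no automorphism reverses a tree edge. The nodes whose bags contain $a_i$ form a $\Gamma$-invariant subtree. Its centre provides a node $x_i$ fixed by $\Gamma$. Hence $\Gamma$ fixes every node of the subtree spanned by $x_1,x_2,x_3$. Some node $x$ of this subtree has $z$ in its bag, as otherwise an adhesion set avoiding $z$ would meet all three paths.

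If $x=x_i$, put $S_i=\{a_i\}$. Otherwise, let $S_i$ be the adhesion set of the first tree edge from $x$ towards $x_i$. Each $S_i$ is $\Gamma$-invariant, has at most two vertices, lies in the bag of $x$, and meets the $i$-th path. If $z$ lies in some $S_i$, its orbit has size at most two.

Otherwise, the paths meet $S_1,S_2,S_3$ in three distinct vertices. A subgroup of index at most 8 in $\Gamma$ fixes all three. The torso at $x$ is a cycle or a 3-connected planar graph, so this subgroup induces at most two automorphisms on it, by Proposition 4.4. The orbit of $z$ thus has size at most 16. ∎

The next proposition caps our count. It plays the part that the bound on nonhomotopic cycles plays in [12].

**Proposition 5.7.** *Let $\mathcal F$ be a family of pairwise disjoint and nonadjacent nonplanar regions, each with at most $s$ terminals. Then $|\mathcal F|\le t(sg)^3$.*

*Proof.* For a vertex set $K$, let $\mathcal F_K=\{Z\in\mathcal F:K\subseteq N(Z)\}$. If $|K|=3$, then $|\mathcal F_K|<t$ by Lemma 4.1.

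Let $|K|\le2$, and take a maximal subfamily of $\mathcal F_K$ whose sets $N(Z)\setminus K$ are pairwise disjoint. The bridges of its members are edge-disjoint and pairwise meet exactly in $K$. By Proposition 4.2, it has at most $g$ members. The union $W$ of their sets $N(Z)\setminus K$ therefore has size at most $sg$.

Every member of $\mathcal F_K$ has a terminal outside $K$. By maximality, it has one in $W$. Hence
$$|\mathcal F_K|\le\sum_{v\in W}|\mathcal F_{K\cup\{v\}}|.$$
Apply this inequality three times, starting from $K=\emptyset$. ∎

## 6 Main proof

### 6.1 The tree of nested regions

We define a rooted tree $\mathcal T$ whose nodes are vertex sets. Each node *owns* some of its vertices.

- The root is $V(G)$, and it owns $R$.
- A planar region owns all its vertices.
- A nonplanar region owns its pins.

The children of a node are the components that remain when its own vertices are deleted from it.

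The children of the root are regions with three terminals. By Proposition 5.4, all nodes other than the root are regions with at most $s$ terminals, and every node owns a vertex. Each vertex has exactly one owner, so $\mathcal T$ has at most $n$ nodes. Two nodes are disjoint and nonadjacent unless one is an ancestor of the other.

The construction involves no choices, since tame functions occur only in the proofs. Thus $\mathcal T$ is invariant and can be computed in polynomial time.

**Lemma 6.1.** *One can compute in polynomial time invariant labels for the vertices of $G$ and the non-root nodes of $\mathcal T$ such that, for every node $Z$:*

1. *at most $\beta$ vertices owned by $Z$ share a label;*
2. *at most $t\beta^3$ children of $Z$ share a label.*

*Proof.* Give one common label to the three vertices of $R$.

If $Z$ is planar, label $z\in Z$ by the canonical form of $B(Z)$ in which the terminals have one colour, $z$ has a second, and all other vertices have a third. By Proposition 5.6, at most $16s^3\le\beta$ vertices of $Z$ share a label.

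If $Z$ is nonplanar and $z$ is a pin, each triple $\tau$ gives a pair: the size of the class of $z$ in $\mathcal P_\tau$, and the number of that class. Label $z$ by the lexicographically least of these pairs. By Proposition 5.5, its first entry is at most $rt$. For a given label, each of the at most $s^3$ triples accounts for at most one class. This proves (1).

Every neighbour of a child of $Z$ is owned by $Z$ or is a terminal of $Z$. For the present purpose, give all terminals of $Z$ one new label, which is then used at most $s\le\beta$ times. Label each child by the three smallest labels of its neighbours, counted with multiplicity. At most $\beta^3$ sets of three vertices carry these labels. By Lemma 4.1, each such set lies in the neighbourhood of fewer than $t$ children. This proves (2). ∎

### 6.2 Growth along nested regions

Multiplying the bounds of Lemma 6.1 along a branch would give a bound exponential in the height of $\mathcal T$. A growth argument, similar in outline to that of [12], avoids this loss.

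**Definition (Core, multiplicity).** A *core* is a nonplanar region of $\mathcal T$ with no nonplanar child. For a node $Z$, let $\nu(Z)$ be the number of cores in its subtree. If $Z$ is not the root, its *multiplicity* $m(Z)$ is the number of children of its parent that have the same label and the same value of $\nu$ as $Z$.

**Proposition 6.2.** *Let $Z_0,Z_1,\dots,Z_k$ be a path in $\mathcal T$ that starts at the root, with $k\ge1$. Then*
$$\prod_{i=1}^k m(Z_i)\le t^2(sg)^3\beta^3 .$$
*In particular, only $O(\log g)$ of these nested regions have multiplicity larger than one.*

*Proof.* Planar regions are leaves, so no core is an ancestor of another. By Proposition 5.7, $\nu(Z_0)\le t(sg)^3$.

The node $Z_{i-1}$ has $m(Z_i)$ children that each contain $\nu(Z_i)$ cores. Moving outwards by one layer therefore multiplies the count:
$$\nu(Z_{i-1})\ge m(Z_i)\,\nu(Z_i).$$
If $k\ge2$, then $Z_{k-1}$ is a region with a child. It is thus nonplanar, and $\nu(Z_{k-1})\ge1$. Hence
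$$\prod_{i=1}^{k-1}m(Z_i)\le t(sg)^3,$$
which also holds trivially for $k=1$. Finally, $m(Z_k)\le t\beta^3$ by Lemma 6.1. ∎

### 6.3 The dependence on the genus is quasi-polynomial

**Theorem 1.4 (restated).** *Given a 3-connected graph $G$ and a set $R$ of three vertices, one can compute in time $n^{O(1)}$ an invariant colouring of $(G,R)$ whose classes have $O(g^{43})$ vertices whenever $\mathrm{eg}(G)\le g$.*

*Proof.* Add the missing edges inside $R$. This step is invariant and raises the Euler genus by at most 6. After replacing $g$ by $g+6$, we are in the setting of Subsection 4.3.

Let $v$ be a vertex, and let $Z_0,\dots,Z_k$ be the path from the root to its owner. The colour of $v$ consists of the label of $v$ and the sequence
$$\big(\text{label of }Z_i,\ \nu(Z_i),\ m(Z_i)\big)_{1\le i\le k}.$$
This colouring is invariant. It is computed in polynomial time, without knowledge of $g$.

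Any node has either no child or exactly $m(Z_i)$ children with the $i$-th triple of this sequence. So at most $\prod_i m(Z_i)$ nodes have the same sequence as $Z_k$. Each of them owns at most $\beta$ vertices with the label of $v$. By Proposition 6.2, the class of $v$ has size at most $t^2(sg)^3\beta^4$. Since $t=O(g)$, $s=O(g^2)$ and $\beta=O(g^8)$, this is $O(g^{43})$. ∎

Corollary 1.5 follows, because every orbit of a group that preserves $R$ lies in one colour class.

**Theorem 1.3 (restated).** *Isomorphism of $n$-vertex graphs of Euler genus at most $g$ can be tested deterministically in time $2^{O((\log g)^c)}n^{O(1)}$.*

*Proof.* Taking minors does not increase the Euler genus. By Proposition 4.5, it therefore suffices to compare two coloured 3-connected graphs $G$ and $G'$.

Fix a set $R$ of three vertices of $G$. For each set $R'$ of three vertices of $G'$, refine the given vertex colours by the colourings of $(G,R)$ and $(G',R')$ from Theorem 1.4. Then compare the refined graphs by Lemma 4.7, with $k=O(g^{43})$.

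An isomorphism of the refined graphs is an isomorphism from $G$ to $G'$. Conversely, an isomorphism $\varphi:G\to G'$ preserves the refined colours when $R'=\varphi(R)$, by invariance. There are at most $n^3$ choices of $R'$, and each takes time $2^{O((\log g)^c)}n^{O(1)}$. ∎

## 7 Conclusion

We have not tried to optimise the exponent 43. Most of it comes from Lemma 6.1, where we twice range over all triples of vertices.

**Open problem.** *Do Theorem 1.4 and Corollary 1.5 hold with the bound $O(g)$?*

The genus enters the proof in two places: through the exclusion of $K_{3,t}$, and through the cap in Proposition 5.7. The first use is tied to the number three, since a harmonic function has one positive, one negative and one zero set. Larger excluded minors seem to need another construction of the layers.

**Open problem.** *Can isomorphism of $K_h$-minor-free graphs be tested in time $2^{(\log h)^{O(1)}}n^{O(1)}$?*

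## Appendix: Lower bound for the colour classes

The graph $K_{3,2g+2}$ is 3-connected and has Euler genus $g$ [19, Section 4.4]. If $R$ is its smaller side, then the larger side is one orbit. So the bounds in Theorem 1.4 and Corollary 1.5 cannot be smaller than $2g+2$.

Both hypotheses are needed, even for planar graphs. A bipyramid over a long cycle keeps a large orbit when its two apexes are fixed. The 2-connected graph $K_{2,n}$ keeps a large orbit when any three vertices are fixed.
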